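\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\N}{{\mathbb N}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\CP}{{\mathbb{CP}}^1}
\newcommand{\CT}{{\mathcal T}}
\newcommand{\CH}{{\mathcal H}}
\newcommand{\CJ}{{\mathcal J}}
\newcommand{\CS}{{\mathcal S}}
\newcommand{\CX}{{\mathcal X}}
\newcommand{\FA}{{\mathfrak A}}
\newcommand{\D}{{\mathsf D}}
\newcommand{\ri}{{\rm i}}
\newcommand{\st}{{\rm st}}
\newcommand{\ve}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\one}{{\bf 1}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\supp}{supp}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

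\title[Growth of Sobolev norms at every frequency]{Failure of Reducibility and Growth of Sobolev Norms at Every Frequency}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that, in dimension $d\geq6$, no non-resonance condition protects the quantum harmonic oscillator from small bounded potentials. We construct one smooth bounded time-periodic potential such that, for {\it every} non-zero coupling constant and {\it every} non-zero frequency, the Floquet operator has absolutely continuous spectrum and Sobolev norms grow polynomially. As an application, polynomial growth at every frequency is generic among smooth time-periodic potentials vanishing at infinity.
\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper is the periodically forced Schr\"odinger equation
\begin{equation}\label{eq}
\ri\partial_t\psi=\bigl(\CT+\lambda V(\omega t,x)\bigr)\psi,\qquad x\in\R^d,
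\end{equation}
which is built from
\begin{itemize}
\item the {\it quantum harmonic oscillator} (QHO) $\CT:=\frac12(-\Delta+|x|^2)$,
\item a real {\it potential} $V\in C_b^\infty(\T\times\R^d)$, that is, bounded together with all its derivatives, where $\T=\R/2\pi\Z$,
\item a {\it coupling constant} $\lambda\in\R^*$ and a {\it frequency} $\omega\in\R^*$.
\end{itemize}
We write $U(t)$ for the propagator from time $0$ to time $t$, and call $U(2\pi/|\omega|)$ the {\it Floquet operator}.

\subsection{Reducibility}

Liang and Zhao \cite{LZ} observe that a time-dependent quadratic Hamiltonian can always be conjugated to $\CT$ if the conjugation is only required to be $L^2$-unitary. The content of KAM theory is that, for small periodic or quasi-periodic forces, the conjugation can be chosen with the same periodicity as the force. We call Eq.~(\ref{eq}) {\it reducible} if a $2\pi/|\omega|$-periodic unitary transformation conjugates it to an autonomous equation with pure point spectrum. The Floquet operator then has pure point spectrum too.

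Since the work of Enss--Veseli\'c \cite{EV83}, the expectation has been that a small force produces only bound states unless it resonates with the oscillator. Reducibility for small $\lambda$ and most frequencies has been proved for decaying potentials in dimension one \cite{Wan08,GT11}, and in every dimension by Gr\'ebert--Paturel \cite{GP19}. For potentials analytic in time, Liang and Wang weakened the decay to a logarithmic one \cite{WL17,LW22}. It is natural to ask whether decay is needed at all, a question usually attributed to Eliasson when $d=1$. In high dimension the answer is that, without decay, there may be no good frequency and no good coupling constant.

\begin{thm}\label{thm-ac}{\bf (Failure of reducibility)}
Let $d\geq6$. There is a real potential $V\in C_b^\infty(\T\times\R^d)$, analytic in $\theta\in\T$, such that for all $\lambda,\omega\in\R^*$ the Floquet operator of Eq.~(\ref{eq}) has non-empty absolutely continuous spectrum. In particular, Eq.~(\ref{eq}) is never reducible.
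\end{thm}

\subsection{Growth of Sobolev norms}

For $s\geq0$, let $\CH^s$ be the domain of $\CT^{s/2}$, with norm $\|u\|_s:=\|\CT^{s/2}u\|_{L^2}$. Multiplication by $V$ is bounded on $\CH^s$. Hence $U(t)$ and its inverse are bounded on $\CH^s$, locally uniformly in $t$. The known ways to make these norms grow for the QHO are of three kinds.
\begin{itemize}
\item One can use a periodic force whose frequency is commensurate with that of the oscillator, as in Graffi--Yajima \cite{GY00}, Delort \cite{Del14}, Bambusi--Gr\'ebert--Maspero--Robert \cite{BGMR18} and Maspero \cite{Mas22,Mas23}.
\item One can use a perturbation of the same order as $\CT$. Parametric resonance then gives exponential growth on small intervals of parameters, see \cite{LZZ21}.
\item One can give up periodicity and tune the time dependence to the oscillator, as in Faou--Rapha\"el \cite{FR23}, Thomann \cite{Tho21} and Liang--Zhao \cite{LZ}.
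\end{itemize}
In the opposite direction, suppose that the perturbation has a symbol of order lower than that of $\CT$, which gains decay under every differentiation in phase space. Then for Diophantine $\omega$ the norms are $O(t^\epsilon)$ for all $\epsilon>0$, by \cite{BGMR21}. To our knowledge, no bounded potential was known to produce growth for the QHO on a set of frequencies of positive measure.

\subsubsection{Growth at every frequency}

\begin{thm}\label{thm-growth}
Let $d\geq6$, and let $V$ be the potential constructed for Theorem \ref{thm-ac}. Let $\lambda,\omega\in\R^*$, and let $V_0\in C_c^\infty(\T\times\R^d)$ be real. For the equation
\begin{equation}\label{eq2}
\ri\partial_t\psi=\bigl(\CT+\lambda V(\omega t,x)+V_0(\omega t,x)\bigr)\psi,
\end{equation}
there is a non-zero $\psi_*\in L^2$ with the following property. If $s>0$, $\psi(0)\in\CH^s$ and $\la\psi(0),\psi_*\ra\neq0$, then
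\begin{equation}\label{growth}
\lim_{t\to+\infty}\|\psi(t)\|_s=\infty,\qquad
\liminf_{T\to+\infty}\ T^{-\frac s2}\cdot\frac1T\int_0^T\|\psi(t)\|_s^2\,dt>0 .
\end{equation}
\end{thm}

Thus all data outside a closed hyperplane, including an open dense set of Schwartz functions, grow at least like $t^{s/4}$ on average. In particular the $t^\epsilon$ bound of \cite{BGMR21} does not extend to $C_b^\infty$ potentials, at any frequency.

\subsubsection{Generic potentials vanishing at infinity}

Let $\CX$ be the Fr\'echet space of real $V\in C_b^\infty(\T\times\R^d)$ which tend to zero, together with all their derivatives, as $|x|\to\infty$. The next result shows that the rate of decay in \cite{GP19,LW22} cannot be replaced by mere decay, and that failure is the typical case.

\begin{thm}\label{thm-generic}
Let $d\geq6$. There is a residual set of $V\in\CX$ such that, for all $\lambda,\omega\in\R^*$, the solutions of Eq.~(\ref{eq}) with data in a residual subset of $\CS(\R^d)$ satisfy
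$$\limsup_{t\to+\infty}\ t^{-\varsigma s}\|\psi(t)\|_s=\infty,\qquad\forall\ s>0,\quad\forall\ \varsigma<\tfrac14 .$$
\end{thm}

\begin{remark}
The proof uses three commuting rotations of $\R^d$, which is why $d\geq6$. We prove nothing in dimensions $d\leq5$, and we do not claim that the exponent $s/4$ is optimal.
\end{remark}

\subsubsection{The mechanism}

Write $\R^6=\C^3$. In the frame rotating with the oscillator, $\CT$ becomes a Landau Hamiltonian. A static potential confines $z_3$ to two levels and drives $[z_1:z_2]$ round a circle in $\CP$, more and more slowly as the energy increases. On its way the particle crosses three zones (two if $\omega$ is rational). In each zone one harmonic of the force exchanges the two levels adiabatically, and such an exchange is insensitive to small changes of $\omega$. We do not follow any trajectory. Instead we glue invariants of the separate zones into one observable, which is conserved up to a smoothing error. The trace of this error is a flux of energy to infinity, and it can be computed exactly.

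Several of these ideas come from elsewhere. The cycle of exchanges is that of anomalous Floquet insulators \cite{KBRD10,RLBL13}. Topological pumping of energy by a drive was proposed in \cite{MRH17,KNGMM18}, and a topological source of continuous spectrum for driven two-level systems appears in \cite{BJL92}. The link between a non-zero flux and absolutely continuous spectrum is developed in \cite{ABJ20}. What is new here is an exact realization of such a pump by an arbitrarily small scalar potential, at all frequencies.

Section \ref{sec-pre} sets up a calculus of localized operators, and Section \ref{sec-obs} constructs the observable. The three theorems are proved in Section \ref{sec-growth} from an abstract result, Theorem \ref{thm-abs}.

\section{Preliminaries}\label{sec-pre}

In Sections \ref{sec-pre} and \ref{sec-obs} and in the appendix, $d=6$. An operator is called {\it smoothing} if its kernel is a Schwartz function.

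\subsection{The Landau Hamiltonian}

Write $x=(z,z_3)\in\C^2\times\C$, with $z=(z_1,z_2)$ and $\varphi_j=\arg z_j$. Set
$$A_j:=\partial_{\bar z_j}+\frac{z_j}2,\qquad L_j:=-\ri\partial_{\varphi_j},\qquad L:=\sum_{j=1}^3L_j,\qquad H_0:=2\sum_{j=1}^3A_j^*A_j .$$
Then $[A_j,A_j^*]=1$ and
\begin{equation}\label{landau}
\CT=H_0+L+3,\qquad L_j=|z_j|^2-z_jA_j^*-\bar z_jA_j .
\end{equation}
The six commuting operators $A_j^*A_j$ and $A_j^*A_j+L_j$ have simple joint spectrum $\N^6$. The kernel of $A_j$ in $L^2(\C)$ is spanned by the functions $z_j^\ell e^{-|z_j|^2/2}$, $\ell\geq0$. We denote by $P_\ell$ the projection onto $\{L_3=\ell\}$.

For $\sigma=[z]\in\CP$ we use the coordinates
$$p:=|z_2|^2/|z|^2\in[0,1],\qquad q:=\varphi_2-\varphi_1\in\T .$$
Fix a smooth $\vartheta:\R\to[0,1]$, equal to $0$ on $]-\infty,\frac12]$ and to $1$ on $[1,\infty[$. A smooth function $\zeta$ on $\CP$ is identified with the function
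$$\vartheta(|z|)\,\zeta([z])+(1-\vartheta(|z|))\,\zeta([1:0])$$
on $\R^6$. It commutes with $L$ and $L_3$, and its derivatives of order $k$ are $O(\la z\ra^{-k})$. For two real functions $\eta,\zeta$ on $\CP$, put
$$\CJ(\eta,\zeta):=2\ri\sum_{j=1,2}\bigl(A_j^*\,\eta\,(\partial_{\bar z_j}\zeta)-\eta\,(\partial_{z_j}\zeta)\,A_j\bigr).$$
This operator commutes with $L$ and $L_3$, and $\ri[\CT,\zeta]=\ri[H_0,\zeta]=\CJ(1,\zeta)$.

\subsection{Localized operators}

A {\it word} is a finite product of the $A_j$ and $A_j^*$. Let $\FA$ be the set of operators $B$ such that, for all words $\mathcal W,\mathcal W'$ and all $N$, the kernel of $\mathcal WB\mathcal W'$ is
\begin{equation}\label{kernel}
O\bigl(\la z_3\ra^{-N}\la x-x'\ra^{-N}\bigr).
\end{equation}
For an open set $O\subset\CP$, we write {\it $B\equiv0$ on $O$} if (\ref{kernel}) holds with an extra factor $\la z\ra^{-N}$ whenever $[z]$ stays in a compact subset of $O$. For families depending on $\theta\in\T$, all estimates are understood to be uniform in $\theta$.

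The following facts are immediate from (\ref{kernel}). The set $\FA$ is a $*$-algebra of bounded operators, and $\{B\equiv0\text{ on }O\}$ is a two-sided $*$-ideal. Both are stable under multiplication, on either side, by words, by $C_b^\infty$ functions, by $z_3$ and $\bar z_3$, and by rotations of $z_3$. Hence they are stable under $P_\ell$, $L_3$ and $\CJ(\eta,\zeta)$. If $W\in C_b^\infty$ vanishes for $[z]\in O$ and $|z|$ large, then $WB\equiv BW\equiv0$ on $O$. If $B\equiv0$ near every point of $\CP$, then $B$ is smoothing.

\begin{prop}\label{prop-trace}
Let $B\in\FA$. Then $\|\one_{\CT\leq E}B\|_{HS}\leq CE$ for $E\geq1$. For all $n,m\in\Z$, the operator $\one_{L-nL_3\leq m}B$ is smoothing.
\end{prop}
\proof Put $\Lambda:=H_0+L_3+1$. The operator $\Lambda^NB$ is bounded for each $N$, and $\Lambda$ is comparable to $1$ plus the sum of four of the six quantum numbers. Hence $\tr(\one_{\CT\leq E}\Lambda^{-6})\leq CE^2$, which gives the first claim.

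By (\ref{landau}), $\CT\leq C_{n,m}\Lambda$ on the range of $\one_{L-nL_3\leq m}$, and these operators commute. The kernel of $\Lambda^NB\CT^M$ is $O(\la x\ra^{2M}\la x-x'\ra^{-7})$, so $\CT^{-M}\Lambda^NB\CT^M$ is bounded. Thus $\CT^{N-M}\one_{L-nL_3\leq m}B\CT^M$ is bounded for all $N,M$.\qed

\medskip

We call $K=H_0+\delta L_3+W$ {\it admissible} if $0\leq\delta\leq1$ and $W\in C_b^\infty$ is real, homogeneous of degree $0$ in $z$ for $|z|\geq2$, and satisfies
$$W\geq-1,\qquad \liminf_{|z_3|\to\infty}\ \inf_zW\geq0 .$$
Note that $H_0+\delta L_3\geq0$. The {\it fibers} of $K$ over $\sigma$ are the operators $2A_3^*A_3+\delta L_3+W(z,\cdot)$ on $L^2(\C)$, for $[z]=\sigma$ and $|z|=2$.

\begin{prop}\label{prop-loc}
Let $K,K'$ be admissible, with the same $\delta$, and let $f$ be smooth with $\supp f\subset\ ]-\infty,0[$.
\begin{itemize}
\item[(i)] $f(K)\in\FA$.
\item[(ii)] If $W=W'$ for $[z]\in O$, $|z|\geq2$, then $f(K)\equiv f(K')$ on $O$.
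\item[(iii)] If the spectra of the fibers over $\sigma$ avoid $\supp f$, then $f(K)\equiv0$ near $\sigma$. If $W$ commutes with $L_3$ and these spectra avoid $\supp f$ in the sector $L_3=\ell$, then $P_\ell f(K)\equiv0$ near $\sigma$.
\end{itemize}
\end{prop}
\proof As the operators are bounded below, we may take $f$ compactly supported.

(i) For $R$ large, $\widetilde K:=H_0+\delta L_3+\vartheta(|z_3|/R)W$ lies above $\supp f$, so $f(\widetilde K)=0$. Apply Lemma \ref{lem-wave} to $K$ and $\widetilde K$ with $r=(|z_3|-R)_+$. Homogeneity is not used here.

(ii) Apply Lemma \ref{lem-wave} with $r$ a small multiple of $|z|$, and combine the result with (i).

(iii) Fix $z^0$ with $[z^0]=\sigma$ and $|z^0|=2$. If $W$ is replaced by $W(z^0,z_3)$, the spectrum of $K$ becomes the spectrum of the fiber plus $2\N$, which avoids $\supp f$. Choose $\widetilde W$ uniformly close to $W(z^0,z_3)$ and equal to $W$ for $z$ large in a narrow cone around $z^0$. The corresponding operator satisfies $f(\widetilde K)=0$. As in (ii), the kernel of $f(K)$ decays rapidly over a smaller cone. Finitely many such cones cover the circle over $\sigma$. In the second case we take $\widetilde W$ commuting with $L_3$, and obtain $P_\ell f(\widetilde K)=0$.\qed

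\section{An almost conserved observable}\label{sec-obs}

\subsection{The model potential}

Put $\kappa:=10^{-4}$, and let $\ve_0,g_0$ be the constants of Lemma \ref{lem-fiber}. The model depends on $p_0\in\ ]0,\frac14[$, on $g\in\ ]0,g_0]$, and on a {\it cycle}, by which we mean a family
$$(n_a,k_a)\in\Z^2,\qquad a\in\Z/J\Z,\qquad J\in\{2,3\}.$$
We rescale the coordinates on $\CP$ as
$$\rho:=p/p_0,\qquad y:=\frac{10Jq}{2\pi}\in\R/10J\Z,\qquad y_a:=y-10a .$$
Fix smooth functions with values in $[0,1]$ as follows.
\begin{itemize}
\item $Z(p)$ is non-decreasing, $Z\leq\frac12$, and $Z=\rho/10$ for $\rho\leq2$.
\item $\alpha(\rho)$ is supported in $[0.2,0.8]$ and equals $1$ on $[0.3,0.7]$.
\item $\beta(y)$ is $10$-periodic, equals $1$ on $[4,7]$ and vanishes on $[8,13]$.
\item $b(y)$ is supported in $]2,5[$ and equals $1$ on $[3,4]$.
\end{itemize}
With $\tau:=\kappa(2\alpha(\rho)\beta(y)-1)$, define
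\begin{eqnarray*}
V^\st&:=&Z(p)+(\tau-4|z_3|^2)\,e^{-|z_3|^2},\\
W_a&:=&g\,\vartheta(|z|-1)\,\alpha(\rho)\,b(y_a)\,e^{-|z_3|^2}\,{\rm Re}\bigl(z_3\,e^{\ri(n_a-1)\varphi_1-\ri k_a\theta}\bigr),\\
V^\circ&:=&V^\st+\sum_aW_a .
\end{eqnarray*}
For $0<\ve\leq\ve_0$ and $\omega\in\R^*$, the Heisenberg derivative of a family $B(\theta)$ is
$$\D B:=\omega\partial_\theta B+\ri[\CT+\ve V^\circ(\theta),B].$$

\begin{prop}\label{prop-main}
Assume that $\delta_a:=n_a-k_a\omega\in[0,\kappa\ve/8]$ for all $a$, and that the numbers $c_0^a,c_1^a\in[-\kappa\ve,\kappa\ve]$ satisfy
\begin{equation}\label{cycle}
c_1^a=c_0^{a-1}-\delta_a,\qquad c_0^a=c_1^{a-1}+\delta_a,\qquad\forall\ a\in\Z/J\Z .
\end{equation}
Then there is a smooth family $F(\theta)\in\FA$ such that $F\geq0$, $F\equiv0$ on $\{\rho>0.8\}$, $\D F$ is smoothing, and
\begin{equation}\label{flux}
\int_\T\tr(\D F)\,d\theta=\sum_an_a\bigl(c_1^a-c_1^{a-1}\bigr).
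\end{equation}
\end{prop}

The proof occupies the rest of this section.

\subsection{Local invariants}

Consider
$$K^\st:=H_0+\ve V^\st,\qquad K_a(\theta):=K^\st+\delta_aL_3+\ve W_a(\theta),\qquad N_a:=L-n_aL_3 .$$
The operators $K^\st$ and $K_a$ are admissible. The first commutes with $L$ and $L_3$, and the second with $N_a$. Moreover,
\begin{eqnarray*}
K_a(\theta)&=&e^{-\ri k_a\theta L_3}K_a(0)\,e^{\ri k_a\theta L_3},\\
\CT+\ve V^\st+\ve W_a&=&K_a+N_a+k_a\omega L_3+3 .
\end{eqnarray*}
Therefore, for $f$ as in Proposition \ref{prop-loc},
\begin{equation}\label{inv}
\D f(K_a)=\ri\ve\sum_{a'\neq a}[W_{a'},f(K_a)],\qquad
\D\bigl(P_\ell f(K^\st)\bigr)=\ri\ve\sum_{a'}[W_{a'},P_\ell f(K^\st)].
\end{equation}

Let $E_*:=-\frac{19}{20}\ve$ and $I:=[E_*-5\kappa\ve,E_*+5\kappa\ve]$. The fibers of $K^\st$, $K^\st+\delta_aL_3$ and $K_a$ have the form $\ve Z(p)+h$, with $h$ as in Lemma \ref{lem-fiber}. By that lemma,
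\begin{equation}\label{window}
\parbox{0.82\textwidth}{\it all of the fiber spectrum lies above $I$, except possibly the two lowest eigenvalues; these two lie below $I$ if $\rho\leq0.3$, and above $I$ if $\rho\geq0.7$.}
\end{equation}
The same lemma and $2A_1^*A_1+2A_2^*A_2\geq0$ show that $K^\st+\delta_aL_3$ lies above $I$ in every sector $L_3\notin\{0,1\}$. Hence
\begin{equation}\label{two}
f(K^\st+\delta_aL_3)=\sum_{\ell=0,1}P_\ell f(K^\st+\ell\delta_a)\qquad\text{if }\supp f\subset\ ]-\infty,\max I].
\end{equation}

Fix a smooth real $\chi$, equal to $1$ on $]-\infty,E_*-\kappa\ve]$ and to $0$ on $[E_*+\kappa\ve,\infty[$. We cover $\CP$ by the open sets
$$O^{\rm in}=\{\rho<0.2\},\quad O^{\rm out}=\{\rho>0.8\},\quad O_a^\st=\{5<y_a<12\},\quad O_a^{\rm ex}=\{1<y_a<6\},$$
where the last two families exclude the poles $p=0,1$. To each set $O$ we attach an operator $B\in\FA$ with $\D B\equiv0$ on $O$.

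\smallskip

\noindent{\it Static zones.} Let
$$B_a^\st:=\sum_{\ell=0,1}P_\ell\,\chi(K^\st-c_\ell^a),\qquad B^{\rm in}:=B_0^\st,\qquad B^{\rm out}:=0 .$$
All the $W_{a'}$ vanish over $O_a^\st$ and $O^{\rm in}$. So (\ref{inv}) gives the required property.

\smallskip

\noindent{\it Exchange zones.} Fix $a$, and let $E_-(\sigma)\leq E_+(\sigma)$ be the two lowest eigenvalues of the fibers of $K_a$ over $\sigma$. They depend neither on $\theta$ nor on $\varphi_1$, since changing these only rotates $z_3$. On the compact set $\{1\leq y_a\leq6,\ 0.3\leq\rho\leq0.7\}$, either $b(y_a)>0$ or $\tau=\pm\kappa$. By Lemma \ref{lem-fiber}, $E_+-E_-$ has a positive minimum there.

Write
$$\chi(\cdot-c_0^{a-1})-\chi(\cdot-c_0^a)=\sum_lf_l,$$
a finite sum of smooth functions, where $f_l$ is supported in a closed interval $I_l\subset I$ shorter than this minimum. By (\ref{window}), the sets
$$\Sigma_l^\pm:=\{\sigma:\ 1\leq y_a\leq6,\ E_\pm(\sigma)\in I_l\}$$
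are compact and disjoint. Choose a smooth $\xi_l$ on $\CP$, equal to $1$ near $\Sigma_l^-$ and to $0$ near $\Sigma_l^+$, and set
$$B_a^{\rm ex}:=\chi(K_a-c_0^a)+\sum_l\xi_l\,f_l(K_a).$$
Near each point of $O_a^{\rm ex}$, either $\xi_l$ is constant or $f_l(K_a)\equiv0$ by Proposition \ref{prop-loc}(iii). Thus $\CJ(1,\xi_l)f_l(K_a)\equiv0$ on $O_a^{\rm ex}$. Together with (\ref{inv}), this gives $\D B_a^{\rm ex}\equiv0$ on $O_a^{\rm ex}$.

\subsection{Gluing}

We check that these operators are equivalent on the overlaps. On $O^{\rm out}$ they are all $\equiv0$, by (\ref{window}) and Proposition \ref{prop-loc}(iii).

Over $O^{\rm in}$, $\{1<y_a<2\}$ and $\{5<y_a<6\}$, the potential $W_a$ vanishes. On these sets, Proposition \ref{prop-loc}(ii) and (\ref{two}) give
\begin{equation}\label{overlap}
B_a^{\rm ex}\equiv\sum_{\ell=0,1}P_\ell\Bigl(\chi(K^\st+\ell\delta_a-c_0^a)+\sum_l\xi_lf_l(K^\st+\ell\delta_a)\Bigr).
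\end{equation}
On $O^{\rm in}$, any function of $K^\st$ supported in $I$ is $\equiv0$. Hence all the $B_a^\st$ and $B_a^{\rm ex}$ are equivalent there.

On $\{1<y_a<2\}$ we have $\tau=-\kappa$. By Lemma \ref{lem-fiber}, $E_-$ belongs to the sector $\ell=0$ and $E_+$ to the sector $\ell=1$. By Proposition \ref{prop-loc}(iii), we may replace $\xi_l$ in (\ref{overlap}) by $1$ for $\ell=0$ and by $0$ for $\ell=1$. Using (\ref{cycle}),
$$B_a^{\rm ex}\equiv P_0\,\chi(K^\st-c_0^{a-1})+P_1\,\chi(K^\st+\delta_a-c_0^a)=B_{a-1}^\st .$$
On $\{5<y_a<6\}$ we have $\tau=\kappa$ wherever the fiber spectrum meets $I$. So the two sectors change roles, and
$$B_a^{\rm ex}\equiv P_0\,\chi(K^\st-c_0^a)+P_1\,\chi(K^\st+\delta_a-c_0^{a-1})=B_a^\st .$$
There are no other overlaps.

Denote the sets and operators above by $O_\nu$ and $B_\nu$. Let $(\zeta_\nu)$ be a subordinate partition of unity, and put $B:=\sum_\nu\zeta_\nu B_\nu$. Then $B\equiv B_\nu$ on $O_\nu$, and
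$$\D B=\sum_\nu\CJ(1,\zeta_\nu)B_\nu+\sum_\nu\zeta_\nu\,\D B_\nu .$$
The second sum is smoothing. Near any point, the $B_\nu$ which contribute to the first sum are equivalent, and $\sum_\nu\CJ(1,\zeta_\nu)=0$. So $\D B$ is smoothing. The family
$$F:=B^*B$$
is smooth in $\theta$ and has all the properties in Proposition \ref{prop-main}, except that (\ref{flux}) remains to be proved.

\subsection{Computation of the flux}

Let $K^0$ be the operator $K^\st$ with $\tau$ replaced by the constant $-\kappa$. The two potentials agree over $\Omega_a:=O^{\rm in}\cup O^{\rm out}\cup\{8<y_a<11\}$. Hence
\begin{equation}\label{cut}
F\equiv\sum_{\ell=0,1}P_\ell\,\chi^2(K^0-c_\ell^a)\qquad\text{on }\Omega_a .
\end{equation}

Choose a new smooth partition of unity $(\zeta_a)_{a\in\Z/J\Z}$ on $\CP$ as follows. For $0.1\leq\rho\leq0.9$, the function $\zeta_a$ depends only on $q$, equals $1$ near $\{1\leq y_a\leq8\}$, and is supported in $\{-2<y_a<11\}$. Then $\zeta_aV^\circ=\zeta_a(V^\st+W_a)$ commutes with $N_a$, and so does $\zeta_a$. Therefore $G_m:=\sum_a\zeta_a\one_{N_a\leq m}$ satisfies
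$$\D G_m=\sum_a\one_{N_a\leq m}\,\CJ(1,\zeta_a)=\sum_a\bigl(\one_{N_a\leq m}-\one_{L\leq m}\bigr)\CJ(1,\zeta_a),$$
where we used $\sum_a\CJ(1,\zeta_a)=0$.

By Proposition \ref{prop-trace}, $G_mF$ is smoothing, so $\int_\T\tr\D(G_mF)\,d\theta=0$. As $m\to+\infty$, $G_m$ tends strongly to the identity. Thus
\begin{equation}\label{flux1}
\int_\T\tr(\D F)\,d\theta=-\lim_{m\to\infty}\sum_a\int_\T\tr\Bigl(\bigl(\one_{N_a\leq m}-\one_{L\leq m}\bigr)\CJ(1,\zeta_a)F\Bigr)d\theta .
\end{equation}

The support of $d\zeta_a$ lies in $\Omega_{a-1}\cup\Omega_a$. Choose $\eta_a^-$ supported in $\Omega_{a-1}$ and $\eta_a^+$ supported in $\Omega_a$, with $\eta_a^-+\eta_a^+=1$ near $\supp d\zeta_a$. Up to a smoothing operator, $\CJ(1,\zeta_a)F$ equals $\CJ(\eta_a^-,\zeta_a)F+\CJ(\eta_a^+,\zeta_a)F$, and in these two terms $F$ may be replaced by the corresponding expression (\ref{cut}). Smoothing errors do not affect the limit, because $\one_{N_a\leq m}-\one_{L\leq m}\to0$ strongly.

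This difference of projections vanishes for $L_3=0$. For $L_3=1$ it equals $\one_{L\leq m+n_a}-\one_{L\leq m}$, which is the sign of $n_a$ times a sum of $|n_a|$ projections $\one_{L=m'}$ with $m'\to\infty$. By Lemma \ref{lem-current}, the trace in (\ref{flux1}) tends to $n_aj_a$, where, with $E(p):=e+\ve Z(p)$,
$$j_a=\frac1{2\pi}\int_0^1\!\!\int_\T\Bigl(\chi^2(E-c_1^{a-1})\,\eta_a^-+\chi^2(E-c_1^a)\,\eta_a^+\Bigr)E'(p)\,\partial_q\zeta_a\,dq\,dp .$$
Since $\int_\T\partial_q\zeta_a\,dq=0$, we may subtract $\chi^2(E-c_1^{a-1})$ from the bracket. What remains is $f(E)\eta_a^+$, where $f:=\chi^2(\cdot-c_1^a)-\chi^2(\cdot-c_1^{a-1})$ is supported in $I$. The function $E(p)$ crosses $I$ monotonically within $0.3<\rho<0.7$, and there $\int_\T\eta_a^+\partial_q\zeta_a\,dq=-1$. Hence
$$j_a=-\frac1{2\pi}\int_\R f=-\frac1{2\pi}\bigl(c_1^a-c_1^{a-1}\bigr).$$
Inserting this in (\ref{flux1}) proves (\ref{flux}).\qed

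\section{Growth rate of Sobolev norms}\label{sec-growth}

We first show that a positive flux forces growth. The argument combines classical ideas from trace class scattering theory \cite{CP76,Pea78} with Guarneri's counting of states \cite{Gua89}.

\begin{thm}\label{thm-abs}
Let $U$ be unitary on $L^2(\R^d)$, and let $F\geq0$ be bounded. Assume that $R:=U^*FU-F$ is trace class, that $\tr R>0$, and that $\|\one_{\CT\leq E}F\|_{HS}\leq CE$ for $E\geq1$. Then $U$ has non-empty absolutely continuous spectrum.

Moreover, there is $\psi_*\neq0$ with the following property. If $s>0$ and $\la u,\psi_*\ra\neq0$, then $\|U^nu\|_s\to\infty$ as $n\to+\infty$, and there is $c>0$ such that, for all large $N$, $\|U^nu\|_s\geq cN^{s/4}$ for at least half of the integers $n\in[1,N]$.
\end{thm}

\proof Let $\Pi_{\rm s}$ and $\Pi_{\rm ac}$ be the singular and absolutely continuous projections of $U$. Write $R=\sum_jr_j\la\cdot,v_j\ra v_j$ with $(v_j)$ orthonormal.

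\smallskip

\noindent{\it Step 1: $\tr(\Pi_{\rm s}R)=0$.} We have $\sum_{n=0}^{N-1}U^{-n}RU^n=U^{-N}FU^N-F$. So, for any finite rank projection $Q\leq\Pi_{\rm s}$,
$$|\tr(\Pi_{\rm s}R)|\leq\frac{2\|F\|\,{\rm rank}\,Q}N+\sum_j|r_j|\max_{0\leq n<N}\|(\Pi_{\rm s}-Q)U^{-n}v_j\|^2 .$$
Given $\eta>0$, choose $j_0$ with $\sum_{j>j_0}|r_j|\leq\eta$. Choose a compact null subset $S$ of the circle with $\|(\Pi_{\rm s}-\one_S(U))v_j\|\leq\eta$ for $j\leq j_0$. Cut the circle into $\lceil2\pi N/\eta\rceil$ equal arcs $\Gamma$. Only $o(N)$ of them meet $S$.

Let $Q$ project onto the span of the vectors $\one_{S\cap\Gamma}(U)v_j$, $j\leq j_0$. Then ${\rm rank}\,Q=o(N)$, and $\|(\Pi_{\rm s}-Q)U^{-n}v_j\|\leq2\eta$ for $j\leq j_0$ and $0\leq n<N$. Let $N\to\infty$, and then $\eta\to0$.

\smallskip

\noindent{\it Step 2: an escaping state.} By Step 1, $\tr(\Pi_{\rm ac}R)>0$. In particular $\Pi_{\rm ac}\neq0$. The spectral theorem identifies the range of $\Pi_{\rm ac}$ with a sum of spaces $L^2(S_k,d\varphi/2\pi)$, on which $U$ is multiplication by $e^{\ri\varphi}$. The vectors $\phi_k=\one_{S_k}$ satisfy
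\begin{equation}\label{frame}
\sum_k\sum_{n\in\Z}|\la v,U^n\phi_k\ra|^2=\|\Pi_{\rm ac}v\|^2 .
\end{equation}
Hence $\tr(\Pi_{\rm ac}R)=\sum_{k,n}\la RU^n\phi_k,U^n\phi_k\ra$, with absolute convergence. For some $\phi=\phi_k$ the sum over $n$ is positive. This sum telescopes and $F\geq0$, so
$$\lim_{n\to+\infty}\la FU^n\phi,U^n\phi\ra>0 .$$

\smallskip

\noindent{\it Step 3: $U^{-n}FU^n\phi$ has a weak limit.} Suppose that $u$ has bounded spectral density. Then $\sum_n|\la RU^n\phi,U^nu\ra|<\infty$ by the Cauchy--Schwarz inequality, so $\la FU^n\phi,U^nu\ra$ converges. Such $u$ are dense in the range of $\Pi_{\rm ac}$.

If $u$ is singular, choose a continuous $0\leq f\leq1$ with $f(U)u$ close to $u$ and $f(U)\phi$ close to $0$. Since $[F,f(U)]$ is compact and $U^n\phi\rightharpoonup0$, it follows that $\la FU^n\phi,U^nu\ra\to0$. So the weak limit $\psi_*$ exists, and $\psi_*\neq0$ by Step 2.

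\smallskip

\noindent{\it Step 4: growth.} If $\la u,\psi_*\ra\neq0$, then $|\la U^nu,FU^n\phi\ra|\geq2c_0>0$ for $n\geq n_0$. By (\ref{frame}),
$$\sum_n\|\one_{\CT\leq E}FU^n\phi\|^2\leq\|\one_{\CT\leq E}F\|_{HS}^2\leq C^2E^2 .$$
So, for all but $n_0+C'E^2$ values of $n\geq1$, we have $|\la\one_{\CT>E}U^nu,FU^n\phi\ra|\geq c_0$, and therefore $\|U^nu\|_s\geq c_1E^{s/2}$. The constants do not depend on $E$. Fixing $E$ arbitrarily large gives the first claim. Taking $E$ to be a small multiple of $\sqrt N$ gives the second.\qed

\subsection{Proof of Theorems \ref{thm-ac} and \ref{thm-growth}}

\subsubsection{Choice of a cycle} We claim that, for all $\omega\in\R^*$ and $0<\ve\leq\ve_0$, there are a cycle and numbers $c_\ell^a$ which satisfy the hypotheses of Proposition \ref{prop-main} and make (\ref{flux}) positive. In both cases below, $(n_0,k_0)=(0,0)$.

If $\omega$ is irrational, the numbers $n-k\omega$ are dense in $\R$. So there are linearly independent $(n_1,k_1)$ and $(n_2,k_2)$ with $0<\delta_1,\delta_2<\kappa\ve/8$. Take $J=3$ and
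$$c_1^a=\delta_{a-1},\qquad c_0^a=\delta_a+\delta_{a+1}.$$
Then (\ref{cycle}) holds, and the right-hand side of (\ref{flux}) equals
$$n_2\delta_1-n_1\delta_2=\omega\,(n_1k_2-n_2k_1).$$
After exchanging the two vectors if necessary, this is positive.

If $\omega$ is rational, take $J=2$ and $n_1=k_1\omega>0$, so that $\delta_0=\delta_1=0$. With $c_0^0=c_1^1=\kappa\ve$ and $c_1^0=c_0^1=0$, (\ref{cycle}) holds, and the flux is $n_1\kappa\ve>0$.

\subsubsection{Construction of $V$} Enumerate by $\nu\geq1$ all pairs consisting of a cycle and an amplitude $\gamma_\nu\in\{\pm2^{-j}:j\in\N\}$. Choose numbers $p_{0,\nu}$ and matrices $M_\nu\in U(2)$ such that the discs $\{[z]:\rho_\nu(M_\nu z)\leq3\}$ are pairwise disjoint, where $\rho_\nu=p/p_{0,\nu}$. Let $V_\nu^\circ$ be the model potential of the $\nu$-th cycle, with $p_0=p_{0,\nu}$ and $g=g_0\exp(-\nu\max_a|k_a|)$. Define
$$V(\theta,x):=\sum_\nu\gamma_\nu\,\vartheta\bigl(|z|/R_\nu\bigr)\,\vartheta\bigl(3-\rho_\nu(M_\nu z)\bigr)\,V_\nu^\circ(\theta,M_\nu z,z_3).$$
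If $d>6$, we take $V$ independent of the remaining variables.

The terms have disjoint supports. By the choice of $g$, their derivatives in $(\theta,z_3)$ are bounded uniformly in $\nu$, and $V$ extends to an entire function of $\theta$, bounded on horizontal strips. A derivative of the $\nu$-th term which involves $z$ is $O_\nu(1/R_\nu)$. We choose $R_\nu\geq4\nu$ so large that all such derivatives of order at most $\nu$ are bounded by $1$. Then $V\in C_b^\infty$.

\subsubsection{Conclusion} Fix $\lambda$, $\omega$ and $V_0$. Choose an amplitude $\gamma$ with $0<\ve:=\lambda\gamma\leq\ve_0$, and then a cycle with positive flux for $\omega$ and $\ve$. Let $\nu$ be the index of this pair. Since $\CT$ is invariant under $U(2)$, we may assume that $M_\nu$ is the identity. Then $\lambda V=\ve V_\nu^\circ$ for $\rho_\nu<2$ and $|z|\geq R_\nu$.

Let $F$ be given by Proposition \ref{prop-main}. If $d>6$, we tensor it with the projection onto the ground state of the remaining oscillators. Put $V':=\lambda V+V_0-\ve V_\nu^\circ$. Since $F\equiv0$ on $\{\rho_\nu>0.8\}$, both $V'F$ and $FV'$ are smoothing. Hence $[V',F]$ is smoothing and has trace zero.

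For the Floquet operator $U$ of Eq.~(\ref{eq2}), we obtain
$$U^*F(0)U-F(0)=\int_0^{2\pi/|\omega|}U(t)^*\bigl(\D F+\ri[V',F]\bigr)(\omega t)\,U(t)\,dt .$$
This operator is trace class, and its trace is $|\omega|^{-1}$ times (\ref{flux}), which is positive. By Proposition \ref{prop-trace}, Theorem \ref{thm-abs} applies. With $V_0=0$ it gives Theorem \ref{thm-ac}. It also gives (\ref{growth}), because the $\CH^s$-norm of a solution changes by a bounded factor during one period.\qed

\begin{remark}
For irrational $\omega$ the trace above is the integer $|n_1k_2-n_2k_1|$, and it does not depend on the size $g$ of the time-dependent terms. The conditions on $\delta_1,\delta_2$ are open. So a single model potential, which is a trigonometric polynomial in $\theta$, already works on an interval of frequencies.
\end{remark}

\subsection{Proof of Theorem \ref{thm-generic}}

Let $V_*$ be the potential just constructed. Fix $s>0$, $\varsigma<\frac14$ and $N\in\N^*$. Call a triple $(V,\lambda,\omega)$ {\it unstable} if the propagator of Eq.~(\ref{eq}) satisfies
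$$\|U(t)u\|_s>N\,t^{\varsigma s}\,\|u\|_N\qquad\text{for some }t\geq1\text{ and some }u\in\CS(\R^d).$$
Suppose that a sequence of potentials $\lambda_jV_j(\omega_jt,x)$ converges boundedly and pointwise. By Duhamel's formula, the solutions with a given datum then converge in $L^2$. The $\CH^s$-norm is lower semicontinuous under this convergence. So if the limit is unstable, the $j$-th triple is unstable for large $j$.

For a compact set $\mathcal C\subset(\R^*)^2$, let $\mathcal O$ be the set of $V\in\CX$ such that $(V,\lambda,\omega)$ is unstable for all $(\lambda,\omega)\in\mathcal C$. By the previous observation and compactness, $\mathcal O$ is open.

To see that it is dense, take $V_0$ in the dense subspace $C_c^\infty$ of $\CX$, and $\mu>0$. By Theorem \ref{thm-growth}, $(V_0+\mu V_*,\lambda,\omega)$ is unstable for all $\lambda,\omega\in\R^*$. By the same observation and compactness,
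$$V_0+\mu\bigl(1-\vartheta(|x|/R)\bigr)V_*\in\mathcal O$$
for $R$ large. This potential tends to $V_0$ in $\CX$ as $\mu\to0$, uniformly in $R\geq1$.

Intersect the sets $\mathcal O$ over $N$, over rational $s$ and $\varsigma$, and over an exhaustion of $(\R^*)^2$ by compact sets. For $V$ in this residual set, and for all $\lambda,\omega$, the seminorms $u\mapsto t^{-\varsigma s}\|U(t)u\|_s$, $t\geq1$, are not equicontinuous on $\CS(\R^d)$. By the Banach--Steinhaus theorem, they are unbounded at every $u$ in a residual set. This proves the theorem for rational $s$ and $\varsigma$. The general case follows from $\|u\|_{s'}\geq\|u\|_s^{s'/s}\|u\|_0^{1-s'/s}$ for $s'\geq s$.\qed

\appendix

\section{Lemmas on Landau Hamiltonians}

The first lemma is the finite propagation speed argument of Cheeger--Gromov--Taylor \cite{CGT82}.

\begin{lemma}\label{lem-wave}
Let $K=H_0+\delta L_3+W$ and $K'=H_0+\delta L_3+W'$, with $0\leq\delta\leq1$ and real $W,W'\in C_b^\infty$. Let $f\in C_c^\infty(\R)$, and let $\mathcal W,\mathcal W'$ be words. There is $M$ such that, for all $N$, the kernel of $\mathcal Wf(K)\mathcal W'$ at $(x,x')$ is $O(\la z_3\ra^M\la x-x'\ra^{-N})$. If $W=W'$ on the ball of center $x$ and radius $r$, then the kernel of $\mathcal W(f(K)-f(K'))\mathcal W'$ obeys this bound with an extra factor $\la r\ra^{-N}$.
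\end{lemma}
\proof Both operators are magnetic Schr\"odinger operators with principal part $-\frac12\Delta$ and with potentials bounded below. For a large constant $C$,
$$f(K)=\int_\R\phi(t)\cos\bigl(t\sqrt{K+C}\bigr)\,dt,\qquad\phi\in\CS(\R),$$
and the same formula holds for $K'$. Solutions of the associated wave equation travel at speed at most $1$, and depend only on the coefficients in their light cone. If $\one_x$ denotes the indicator of the unit ball centered at $x$, it follows that
$$\|\one_xf(K)\one_{x'}\|\leq C_N\la x-x'\ra^{-N},\qquad\|\one_x(f(K)-f(K'))\|\leq C_N\la r\ra^{-N}.$$
The same bounds hold for each function $E^jf(E)$.

Interior elliptic estimates in $x$ and in $x'$ now give pointwise bounds on the kernels. Their constants grow polynomially in $z_3$ and $z_3'$. They are uniform in $z$ and $z'$, because magnetic translations in $z$ commute with all words and with $L_3$, and merely translate $W$. For the difference, use this argument when $|x-x'|\leq r/2$, where $K=K'$ near both points, and use the first bound otherwise.\qed

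\begin{lemma}\label{lem-fiber}
There are $\ve_0,g_0>0$ such that the following holds for $0<\ve\leq\ve_0$, $|\tau|\leq\kappa$, $0\leq\delta\leq\kappa\ve/8$ and $w\in\C$ with $|w|\leq g_0$. Consider on $L^2(\C)$
$$h=2A_3^*A_3+\delta L_3+\ve\bigl(\tau-4|z_3|^2+{\rm Re}(wz_3)\bigr)e^{-|z_3|^2}.$$
\begin{itemize}
\item[(i)] The spectrum of $h$ below $-\frac45\ve$ consists of two eigenvalues, counted with multiplicity. Both lie within $2\kappa\ve$ of $-\ve$.
\item[(ii)] If $w=0$, they belong to the sectors $L_3=0$ and $L_3=1$. The one with $L_3=0$ is strictly the lower if $\tau=-\kappa$, and strictly the upper if $\tau=\kappa$.
\item[(iii)] If $w\neq0$, they are distinct.
\end{itemize}
\end{lemma}
\proof Let $w=0$. In a sector $L_3=\ell<0$, we have $2A_3^*A_3+\delta\ell\geq1$. In a sector $\ell\geq0$, the operator $2A_3^*A_3$ has the simple eigenvalue $0$, and the rest of its spectrum lies in $[2,\infty[$. In the normalized state $h_\ell$ proportional to $z_3^\ell e^{-|z_3|^2/2}$, the means of $e^{-|z_3|^2}$ and $|z_3|^2e^{-|z_3|^2}$ are $2^{-\ell-1}$ and $(\ell+1)2^{-\ell-2}$. So the lowest eigenvalue in this sector is
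$$e_\ell=\delta\ell+\ve\,2^{-\ell}\Bigl(\frac\tau2-\ell-1\Bigr)+O(\ve^2),$$
uniformly in $\ell$, with eigenfunction $h_\ell+O(\ve)$. We have $(\ell+1)2^{-\ell}=1$ for $\ell=0,1$, and $(\ell+1)2^{-\ell}\leq\frac34$ for $\ell\geq2$. Also $e_1-e_0=\delta-\ve\tau/4+O(\ve^2)$. This proves (ii), and (i) for $w=0$. The term containing $w$ has norm at most $\ve|w|$, so (i) holds in general for small $g_0$.

For $w=0$, the two eigenvalues are at distance at least $\ve/6$ from the rest of the spectrum. Hence, for $w\neq0$, they differ by $O(\ve|w|^2)$ from those of the compression of $h$ to the two eigenfunctions at $w=0$. The off-diagonal entry of this $2\times2$ matrix has modulus $\ve|w|(\frac18+O(\ve))$. Its eigenvalues therefore differ by at least $\ve|w|/5$, and (iii) follows.\qed

\medskip

The last lemma is a form of the quantization of the Hall edge current \cite{Hal82}. Recall that
$$K^0=H_0+\ve Z(p)-\ve(\kappa+4|z_3|^2)e^{-|z_3|^2}.$$
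Let $e$ be the number $e_1$ in the previous proof, for $\tau=-\kappa$ and $\delta=0$.

\begin{lemma}\label{lem-current}
Let $\eta,\zeta$ be smooth real functions on $\CP$, and let $f$ be smooth with $\supp f\subset\ ]-\infty,0[$. With $E(p)=e+\ve Z(p)$,
$$\lim_{m\to\infty}\tr\bigl(\one_{L=m}P_1\,\CJ(\eta,\zeta)f(K^0)\bigr)=\frac1{2\pi}\int_0^1\!\!\int_\T f(E(p))\,E'(p)\,\eta\,\partial_q\zeta\,dq\,dp .$$
\end{lemma}
\proof The variable $z_3$ separates and contributes only the eigenvalue $e$. So we work on $L^2(\C^2)$ with
$$H':=2A_1^*A_1+2A_2^*A_2,\qquad Y:=\ve Z,\qquad K':=H'+Y,$$
in the sector $L_1+L_2=m$, after a shift of $m$ by one. All error terms below are uniform in $n$.

In the sector $(L_1,L_2)=(m-n,n)$, the kernel of $H'$ is trivial unless $0\leq n\leq m$. In that case it is spanned by the unit vector $\psi^0$ proportional to $z_1^{m-n}z_2^ne^{-|z|^2/2}$. Under the probability density $|\psi^0|^2$, the variables $|z|^2$, $p$, $q$ are independent, with laws ${\rm Gamma}(m+2)$, ${\rm Beta}(n+1,m-n+1)$ and uniform. In particular,
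$$\|(Y-Y(n/m))\psi^0\|=O(m^{-1/2}).$$
Since $0\leq Y\leq\frac12$, the operator $K'$ has exactly one eigenvalue $\mu<2$ in each of these $m+1$ sectors, and none in the others. This eigenvalue and its normalized eigenfunction satisfy
$$\mu=Y(n/m)+O(m^{-1/2}),\qquad\psi=\psi^0+O(m^{-1/2}).$$

By (\ref{landau}), if $(L_1+L_2)u=m'u$ with $m'\geq1$, then $m'\|\la z\ra^{-2}u\|\leq C\|(1+H')^{1/2}u\|$. As $\|H'\psi\|\leq1$, we obtain
\begin{equation}\label{weight}
\|\la z\ra^{-2}u\|=O(m^{-1})\quad\text{for }u=\psi,\ \psi^0,\ A_j\psi,\ A_j^*\psi,\qquad\|\la z\ra^{-1}\psi\|=O(m^{-1/2}).
\end{equation}
Put $Y_j:=\partial_{\bar z_j}Y$. Applying $A_j$ to the eigenvalue equation, and using (\ref{weight}), we find
\begin{eqnarray*}
(K'+2-\mu)A_j\psi&=&-Y_j\psi,\\
(K'+2-\mu)Y_j\psi&=&2Y_j\psi+[H',Y_j]\psi\ =\ 2Y_j\psi+O(m^{-1}).
\end{eqnarray*}
Since $K'+2-\mu\geq1$, it follows that $A_j\psi=-\frac12Y_j\psi+O(m^{-1})$. Therefore
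\begin{eqnarray*}
\la\CJ(\eta,\zeta)\psi,\psi\ra&=&4\sum_{j=1,2}{\rm Im}\int\eta\,(\partial_{z_j}\zeta)\,(A_j\psi)\,\bar\psi\\
&=&-2\sum_{j=1,2}\int\eta\,{\rm Im}\bigl(Y_j\,\partial_{z_j}\zeta\bigr)|\psi|^2+O(m^{-3/2}).
\end{eqnarray*}
For $|z|\geq1$, we have $Y_j=z_j\,\partial Y/\partial|z_j|^2$ and ${\rm Im}(z_j\partial_{z_j}\zeta)=-\frac12\partial_{\varphi_j}\zeta$. Hence
$$-2\sum_{j=1,2}{\rm Im}\bigl(Y_j\,\partial_{z_j}\zeta\bigr)=|z|^{-2}\,Y'(p)\,\partial_q\zeta .$$
By (\ref{weight}), we may discard the ball $|z|\leq1$ and replace $\psi$ by $\psi^0$, at a cost $O(m^{-3/2})$. Thus
$$\la\CJ(\eta,\zeta)\psi,\psi\ra=\frac{Y'(n/m)}{2\pi m}\int_\T(\eta\,\partial_q\zeta)(n/m,q)\,dq+o(m^{-1}).$$
Multiplying by $f(e+\mu)$ and summing over $0\leq n\leq m$ gives a Riemann sum for the stated integral.\qed

\end{document}
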